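\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\tk}{\mathtt k}
\newcommand{\tn}{\mathtt n}
\newcommand{\tb}{\mathtt b}
\newcommand{\bchi}{\boldsymbol\chi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\av}{av}

\begin{document}

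\title{Quasi-periodic Traveling Rossby Waves for the Unforced $\beta$-plane Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\beta$-plane equation of a two dimensional rotating ideal fluid on a flat torus, with no forcing and no dissipation. We prove that arbitrarily many small Rossby waves can be superposed into real analytic, linearly stable solutions which are quasi-periodic in time and are steady in no moving frame. Waves of this kind were known in the presence of an external force, which prescribes their frequencies. Here the equation has no parameter, and the frequencies are tuned by the amplitudes.

The proof carries the method of Feola and Giuliani, based on traveling embeddings and conservation of momentum, over to Lagrangian coordinates. There the equation becomes a quadratic differential system whose linearization is a time derivative plus an operator of order $-1$. No pseudo differential calculus is needed.
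\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $\beta$-plane equation describes a thin layer of ideal fluid on a rotating planet, near a fixed latitude. Its small oscillations are the Rossby waves. One Rossby wave solves the nonlinear equation exactly, but a sum of waves with different lengths and directions does not. We ask whether such a sum can be corrected to an exact solution that keeps oscillating for all times. With three or more waves the motion is in general steady in no moving frame, and one meets \emph{small divisors}.

Three features make the question difficult. The nonlinearity contains one derivative, whereas the dispersion has order $-1$. The space dimension is two, and the linear frequencies accumulate at zero. Finally there is no parameter: $\beta$ can be scaled out, and on the square torus all the linear frequencies are rational.

Bianchini, Franzoi, Montalto and Terracina \cite{BFMT} constructed quasi-periodic traveling waves for this equation under the action of a quasi-periodic force. The frequency of the force is their parameter, and the argument does not reach the autonomous equation.

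A similar lack of parameters was overcome by Feola and Giuliani \cite{FG} for gravity waves on deep water, in one space dimension. Their idea is to look for solutions that depend on time and space only through $\nu$ phases. The amplitudes then serve as parameters. Conservation of momentum ties the space indices of each small divisor to its time index, and this compensates for a very weak dispersion. We use this idea to prove the following result.

\begin{Teo}\label{thm:1}
On every flat torus and for every $\nu\geq3$, the unforced $\beta$-plane equation has small, real analytic, quasi-periodic traveling waves with $\nu$ rationally independent frequencies. They are steady in no moving frame, and they are linearly stable under perturbations that share their spatial periods.
\end{Teo}

We are not aware of an earlier construction of such solutions without a force. The proof below is self-contained.

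\subsection{Formulation of the problem}

Write $\nabla^\perp=(-\pa_2,\pa_1)$ and $\{f,g\}=\pa_1f\,\pa_2g-\pa_2f\,\pa_1g$. The stream function $\psi(t,x)$, the velocity $\nabla^\perp\psi$ and the vorticity $w=\Delta\psi$ obey
\begin{equation}\label{beta}
\pa_tw+\{\psi,w\}+\beta\,\pa_1\psi=0,\qquad \beta\neq0,
\end{equation}
where $x$ ranges over a flat torus; see \cite{Pe}. The substitution $\psi=\beta\tilde\psi(\beta t,x)$ reduces us to $\beta=1$, which we assume from now on. Then \eqref{beta} says that the potential vorticity $w+x_2$ is constant along particle paths.

\smallskip
\noindent{\bf Linear Rossby waves.} The equation linearized at rest has the solutions $\sin(j\cdot x+\lambda(j)t)$, with the dispersion law
\begin{equation}\label{disp}
\lambda(j):=\frac{j_1}{|j|^2}\quad (j\in\R^2\setminus\{0\}),\qquad \lambda(0):=0 .
\end{equation}

\noindent{\bf Traveling quasi-periodic solutions.} Fix pairwise non-parallel wave vectors $k_1,\dots,k_\nu$ in a lattice of $\R^2$, the \emph{tangential sites}. Set
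\[
\tk x:=(k_i\cdot x)_{i=1}^\nu,\qquad K\ell:=\sum_i\ell_ik_i,\qquad \bar\omega:=(\lambda(k_i))_{i=1}^\nu,
\]
\[
\Gamma:=K\Z^\nu,\qquad S:=\{\pm k_1,\dots,\pm k_\nu\},\qquad S^c:=\Gamma\setminus(S\cup\{0\}).
\]

\begin{Def}{\bf (Quasi-periodic traveling waves).}
A solution of \eqref{beta} is a quasi-periodic traveling wave if $\psi(t,x)=\Psi(\tk x+\omega t)$ for some $\Psi\colon\T^\nu\to\R$ and some rationally independent $\omega\in\R^\nu$. It is \emph{linearly stable} if, for every $s\geq0$, the solutions of the linearized vorticity equation with Fourier support in $\Gamma\setminus\{0\}$ satisfy
\[
\|\dot w(t)\|_{H^s}\le C_s(1+|t|)\|\dot w(0)\|_{H^s}.
\]
\end{Def}

The factor $1+|t|$ allows for the drift of the phases caused by a change of the amplitudes.

The nonlinear shift of the frequencies is governed by an explicit matrix. For $p,q\in\R^2$ let $p\times q:=p_1q_2-p_2q_1$ and
\begin{equation}\label{ES}
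\begin{aligned}
E_\pm(p,q)&:=p_1|q|^2\big(|q|^2\pm2p\cdot q\big)\pm q_1|p|^2\big(|p|^2\pm2p\cdot q\big),\\
\mathsf S(p,q)&:=\frac{(p\times q)^2\,\big(|p|^2-|q|^2\big)\big(|p|^2|q|^2-4(p\cdot q)^2\big)}{2E_+(p,q)E_-(p,q)} .
\end{aligned}
\end{equation}
The function $\mathsf S$ is symmetric. Writing $k_{i,1}$ for the first component of $k_i$, we define
\begin{equation}\label{twist}
\mathbb A_{ii}:=0,\qquad \mathbb A_{ii'}:=k_{i,1}\,|k_{i'}|^4\,\mathsf S(k_i,k_{i'})\quad(i\neq i').
\end{equation}

We take sites of the form $k_i=M\tn_i$, with a \emph{pattern} $\tn_1,\dots,\tn_\nu\in\Z^2$ and $M\in GL_2(\R)$. A pattern is \emph{generic} if its vectors are pairwise non-parallel and $\det\mathbb A$ does not vanish identically as a function of $M$. By Lemma \ref{lem:twist}, all patterns outside the zero set of a non-zero polynomial are generic. For $\nu=2,3$ every pattern of pairwise non-parallel vectors is generic.

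\begin{Teo}{\bf (Quasi-periodic traveling Rossby waves).}\label{thm:2}
Let $\nu\geq2$ and fix a generic pattern. There is an open cone $\mathcal G\subset GL_2(\R)$ of full measure with the following property.

Let $M\in\mathcal G$ and $k_i=M\tn_i$. For every small $\e>0$ there is a compact set $\mathcal C_\e\subset[1,2]^\nu$, with $|[1,2]^\nu\setminus\mathcal C_\e|\le C\e$, such that for each $\xi\in\mathcal C_\e$ equation \eqref{beta} has a quasi-periodic traveling wave $\Psi(\tk x+\omega t)$. The function $\Psi$ is odd and real analytic, $\omega$ is diophantine, and
\begin{equation}\label{expansion}
\Big\|\Psi-\e\sum_{i=1}^\nu\sqrt{\xi_i}\,\sin\theta_i\Big\|_{C^s}\le C_s\e^2,\qquad |\omega-\bar\omega-\e^2\mathbb A\xi|\le C\e^3 .
\end{equation}
The wave is linearly stable. Every fluid particle moves quasi-periodically and stays within distance $C\e$ of its initial position.
\end{Teo}

Some comments on the statement are in order.

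\smallskip
\noindent$\bullet$ The lattice is not used as a parameter in the iteration. Suppose the torus is given, with dual lattice $M_0\Z^2$. Since $\mathcal G$ is an open cone of full measure, the integer matrices $Q$ with $M_0Q\in\mathcal G$ have asymptotic density one. Each of them gives solutions on that torus. This covers the square torus, where $\bar\omega$ is rational.

\smallskip
\noindent$\bullet$ For $\nu\geq3$ the waves are steady in no moving frame. Otherwise \eqref{expansion} would force $\omega=\tk c$ for some $c\in\R^2$. Then $\omega\cdot\ell=0$ on the non-trivial lattice $\{K\ell=0\}$, which is impossible. Thus Theorem \ref{thm:2} implies Theorem \ref{thm:1}.

\smallskip
\noindent$\bullet$ For general $\beta$ the amplitude is $\e|\beta|$. Under fast rotation the waves are therefore large.

\smallskip
\noindent$\bullet$ Not every set of sites on a given torus is covered. If $\Gamma=\Z^2$, a site $(p_1,p_2)$ resonates with $(p_1,-p_2)$ and the zonal mode $(0,2p_2)$; see \cite{LHG}. Hence on the square torus our sites generate a proper sublattice. We make no claim on perturbations with longer periods.

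\smallskip
\noindent{\bf Literature.}

\smallskip
\noindent\emph{The $\beta$-plane equation.} On $\R^2$ small localized solutions disperse, as shown by Elgindi--Widmayer \cite{EW} and Pusateri--Widmayer \cite{PW}. On the torus the classical exact solutions are zonal flows and waves that are steady in a moving frame, such as sums of Rossby waves of equal length. The forced waves of \cite{BFMT} have large amplitude, and the dynamics near them is studied by Feola, Franzoi and Montalto \cite{FFM}.

\smallskip
\noindent\emph{The Euler equations.} For $\beta=0$, quasi-periodic solutions can be obtained without small divisors by gluing compactly supported vortices \cite{CF,EPT}. KAM methods give forced solutions on $\T^3$ \cite{BaM}, vortex patches near Kirchhoff ellipses \cite{BHM}, and spatially quasi-periodic steady flows \cite{FMM}. These three works use an external parameter.

\smallskip
\noindent\emph{Water waves.} Besides \cite{FG} we mention \cite{BBHM} and the three dimensional traveling waves of Feola, Montalto and Terracina \cite{FMT}. In the last two papers the parameter is the depth.

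\subsection{Scheme of the proof}

\noindent$(i)$ \emph{Lagrangian traveling waves.} We impose the traveling ansatz on the particle paths instead of the stream function. Incompressibility and the transport of potential vorticity become two quadratic equations on $\T^\nu$. Their linearization reduces to
\[
\cL=\omega\cdot\pa_\theta+\Delta_Z^{-1}\pa_1,
\]
where $\Delta_Z$ is the Laplacian in Lagrangian coordinates. The transport term has disappeared.

\smallskip
\noindent$(ii)$ \emph{First approximation.} For almost every $M$ there are only trivial resonances, and absence of resonances up to a fixed order is an open condition. This gives an approximate solution and an approximate diagonalization, both to high order in $\e$. The frequency shift is $\e^2\mathbb A\xi$.

\smallskip
\noindent$(iii)$ \emph{Inversion of the linearized operator.} The derivatives of the solution with respect to the phases lie in the approximate kernel of $\cL$. They and their conjugate directions are split off by a conserved symplectic form. The remaining operator is diagonalized along the iteration, one step for each Newton step.

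\smallskip
\noindent$(iv)$ \emph{Non-resonance conditions.} The divisors are $\omega\cdot\ell-\Lambda_j+\Lambda_{j'}$, where momentum forces $j-j'=K\ell$. For large $j$ they are close to $\omega\cdot\ell$. So a bound $\kappa$ on $\omega\cdot\ell$ leaves about $\kappa^{-2}$ values of $j$, and for these we ask only for the bound $\kappa^3$.

\subsection{Comparison with previous KAM results}

Three ingredients come from \cite{FG}: the traveling ansatz combined with the amplitudes as parameters, the proof of a twist condition for generic sites, and the use of two thresholds in $(iv)$. Amplitudes were used as parameters by Kuksin and P\"oschel \cite{KP}. Momentum was exploited in higher dimension in \cite{GY,PP}, and for fluids in \cite{BFMT,FMT}.

The splitting in $(iii)$ is a version of the method of Berti and Bolle \cite{BB} and of the parametrization method \cite{LGJV}. Correcting a torus and its Floquet data together goes back to Moser \cite{Mo}; see also \cite{LV}. We treat parameters on shrinking complex neighborhoods, as in \cite{Po}.

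The main difference from \cite{BFMT,FG,FMT} is the choice of unknown. There the transport operator is straightened anew at each step, and the conjugated operator is analyzed by symbolic calculus. Here the straightening map is itself the unknown, so no composition of functions occurs in the iteration. The Lagrangian equations are those of Cauchy \cite{FV}. That they lose no derivatives is the observation of Ebin and Marsden \cite{EM}.

\smallskip
\noindent{\bf Plan of the paper.} Section \ref{sec:2} introduces the norms, and Section \ref{sec:3} the Lagrangian equations. Section \ref{sec:4} treats resonances, the approximate solution and the twist condition. Section \ref{sec:5} defines the operator in the normal directions. Section \ref{sec:6} contains the Newton step. Section \ref{sec:7} contains the iteration, the measure estimates and the proof of stability.

\section{Functional setting}\label{sec:2}

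Constants $C$ may depend on the sites. They do not depend on $\e$, on $\xi$, on the width $\sigma\in[1,2]$, or on the step of the iteration.

\subsection{Function spaces}

For $f=\sum_\ell f_\ell e^{\ii\ell\cdot\theta}$ on $\T^\nu$, with $|\ell|:=\sum_i|\ell_i|$, set
\[
\|f\|_\sigma:=\sum_\ell e^{\sigma|\ell|}|f_\ell|,\qquad \|f\|_{\sigma,1}:=\|f\|_\sigma+\sum_i\|\pa_{\theta_i}f\|_\sigma,\qquad \av f:=f_0 .
\]
These are algebra norms. If $T_N$ is the truncation to $|\ell|\le N$, then
\begin{equation}\label{cauchy}
\|\pa_{\theta_i}f\|_{\sigma-\delta}\le\delta^{-1}\|f\|_\sigma,\qquad \|f-T_Nf\|_{\sigma-\delta}\le e^{-N\delta}\|f\|_\sigma .
\end{equation}

We think of $f$ as the function $f(\tk a+\omega t)$ of $(t,a)\in\R\times\R^2$. Accordingly $\pa_t:=\omega\cdot\pa_\theta$, and $\pa_m$, for $m=1,2$, multiplies $f_\ell$ by $\ii(K\ell)_m$. The operators $\nabla,\nabla^\perp,\dv,\curl,\Delta$ and the bracket are built from $\pa_1,\pa_2$. We allow $\omega\in\C^\nu$.

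Let $\Pi_0$ be the projection on the modes with $K\ell=0$, that is, the average in $a$. Its range $\mathcal T$ is the algebra of \emph{functions of time only}. The pairing
\[
(f,g):=\Pi_0(fg)\in\mathcal T
\]
is $\mathcal T$-bilinear, and $\pa_1,\pa_2$ are antisymmetric for it. We put $\Delta^{-1}:=0$ on $\mathcal T$. Since $\Gamma$ is discrete, $\Delta^{-1}$ is bounded. Every vector field splits as
\begin{equation}\label{hodge}
Y=\nabla^\perp\Delta^{-1}\curl Y+\nabla\Delta^{-1}\dv Y+\Pi_0Y .
\end{equation}
A function is \emph{normal} if it contains only modes with $K\ell\in S^c$. Equivalently, $\Pi_0f=0$ and $(f,\sin\theta_i)=(f,\cos\theta_i)=0$ for all $i$.

\subsection{Linear operators}

An operator is \emph{momentum preserving} if
\[
(Rf)_\ell=\sum_{\ell'}R(\ell-\ell',K\ell)f_{\ell'}
\]
for some symbol $R(\ell,j)$, $\ell\in\Z^\nu$, $j\in\Gamma$. Such operators commute with multiplication by elements of $\mathcal T$. With $\langle j\rangle:=\max\{1,|j|\}$, define
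\[
|R|^0_\sigma:=\sum_\ell e^{\sigma|\ell|}\sup_j|R(\ell,j)|,\qquad |R|_\sigma:=\sum_\ell e^{\sigma|\ell|}\sup_j\,\langle j\rangle|R(\ell,j)| .
\]
We say that $R$ has \emph{order $-1$} if $|R|_\sigma<\infty$. The symbol of a product is $\sum_{\ell'}R_1(\ell',j)R_2(\ell-\ell',j-K\ell')$. Hence
\[
\|Rf\|_\sigma\le|R|^0_\sigma\|f\|_\sigma,\qquad |R_1R_2|^0_\sigma\le|R_1|^0_\sigma|R_2|^0_\sigma,\qquad |R_1R_2|_\sigma\le|R_1|_\sigma|R_2|^0_\sigma .
\]
The estimates \eqref{cauchy} hold for symbols as well.

Multiplication by $g$ has norm $|g|^0_\sigma=\|g\|_\sigma$. The operator $f\mapsto g\,(h,f)$ has the symbol $\sum_{K\ell'=j}g_{\ell'}h_{\ell-\ell'}$, so that
\begin{equation}\label{rankone}
|g\,(h,\cdot)|_\sigma\le C\big(\|g\|_\sigma+\|\nabla g\|_\sigma\big)\|h\|_\sigma .
\end{equation}
We identify a sequence $\Lambda=(\Lambda_j)$ with the multiplier $f_\ell\mapsto\Lambda_{K\ell}f_\ell$. The commutator $[\pa_t-\ii\Lambda,R]$ has the symbol
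\begin{equation}\label{comm}
\ii\,(\omega\cdot\ell-\Lambda_j+\Lambda_{j-K\ell})\,R(\ell,j).
\end{equation}

An operator is \emph{even} or \emph{odd} if $R(-\ell,-j)=\pm R(\ell,j)$. It then preserves or reverses the parity of functions. It is \emph{real} if $R(-\ell,-j)=\overline{R(\ell,j)}$. A real odd operator has a purely imaginary symbol.

\section{The nonlinear functional setting}\label{sec:3}

Here we rewrite \eqref{beta} as an equation for the particle paths, and we compute its linearization. We look for
\[
Z=a+\e\,\zeta(\tk a+\omega t),\qquad \zeta\colon\T^\nu\to\C^2\ \text{odd},\qquad \Pi_0\zeta=0 .
\]
The matrix $DZ=I+\e D\zeta$ and the brackets $\{f,Z_m\}$ are functions on $\T^\nu$. Define $\cF=(\cF_1,\cF_2)$ by
\begin{equation}\label{F}
\cF_1(\zeta,\omega):=\sum_{m=1}^2\{\pa_t\zeta_m,Z_m\}+\zeta_2,\qquad \cF_2(\zeta):=\dv\zeta+\e\{\zeta_1,\zeta_2\}.
\end{equation}
Then $J:=\det DZ=1+\e\cF_2$. The function $\cF_1$ is odd and $\cF_2$ is even. Since brackets are divergences, $\Pi_0\cF=0$.

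Assume $\bar\omega_i\neq0$ for all $i$. Let $\xi$ lie in the complex neighborhood $\cU_0$ of $[1,2]^\nu$ of radius $1/4$. At $\e=0$, $\omega=\bar\omega$, the equation $\cF=0$ has the solution
\begin{equation}\label{zeta0}
\zeta^{(0)}:=\nabla^\perp\chi^{(0)},\qquad \chi^{(0)}:=-\sum_ic_i\cos\theta_i,\qquad c_i:=\sqrt{\xi_i}/\bar\omega_i .
\end{equation}
We call $(\zeta,\omega,\e)$ \emph{admissible} at width $\sigma$ if
\begin{equation}\label{adm}
\|\zeta-\zeta^{(0)}\|_{\sigma,1}+|\omega-\bar\omega|+|\e|<\rho .
\end{equation}
The constant $\rho>0$ is chosen so small that the Neumann series below converge.

\begin{lemma}{\bf (Return to Eulerian variables).}\label{lem:euler}
Let $(\zeta,\omega,\e)$ be real and admissible, and set
\[
\Theta(\theta):=\theta+\e\,\tk\zeta(\theta),\qquad U:=\e(\pa_t\zeta)\circ\Theta^{-1},\qquad \Psi:=\Delta^{-1}\curl U .
\]
If $\cF=0$, then $\Psi$ is odd and analytic, $\Psi(\tk x+\omega t)$ solves \eqref{beta}, and $t\mapsto Z(t,a)$ are its particle paths.

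If $(\zeta,\omega)$ is a polynomial in $\e$ and $\cF=O(\e^n)$, then \eqref{beta} holds up to $O(\e^{n+1})$.
\end{lemma}

\begin{proof}
The map $\Theta$ is an odd analytic diffeomorphism of $\T^\nu$, and $\Theta(\tk a+\omega t)=\tk Z+\omega t$. The chain rule and the change of variables $x=Z(t,a)$ give
\[
J\,(\dv U)\circ\Theta=\pa_tJ,\qquad J\,(\curl U)\circ\Theta=\e(\cF_1-\zeta_2),\qquad \Pi_0U=\e\,\Pi_0(J\pa_t\zeta).
\]
Moreover $\pa_t(f\circ\Theta)=(\pa_tf+U\cdot\nabla f)\circ\Theta$ for every $f$.

If $\cF=0$, then \eqref{hodge} yields $U=\nabla^\perp\Psi$, and $w=\Delta\Psi$ satisfies $w\circ\Theta=-\e\zeta_2$. Applying $\pa_t$ we get $\pa_tw+U\cdot\nabla w=-U_2$, which is \eqref{beta}. If $\cF=O(\e^n)$, each of these conclusions holds up to $O(\e^{n+1})$.
\end{proof}

Let $A$ be the adjugate matrix of $DZ$, so that $A\,DZ=DZ\,A=J$. Define
\[
X\chi:=\{\chi,Z\}=DZ\,\nabla^\perp\chi,\qquad \Delta_Zf:=\sum_m\{\{f,Z_m\},Z_m\}=\dv(G\nabla f),
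\]
where $G:=\sum_m\nabla^\perp Z_m\otimes\nabla^\perp Z_m=I+O(\e)$. The operator $\Delta_Z$ is symmetric for the pairing. It is invertible on the functions with $\Pi_0f=0$, and one checks directly that
\begin{equation}\label{inverse}
\Delta_Z^{-1}\dv=\Delta^{-1}\dv\,\big(1+(G-I)\nabla\Delta^{-1}\dv\big)^{-1}.
\end{equation}
The last inverse is a Neumann series in the norm $|\cdot|^0_\sigma$. Hence $\Delta_Z^{-1}\pa_1$ has order $-1$. On the functions with $\Pi_0f=0$ we define
\begin{equation}\label{L}
\cL:=\pa_t+\Delta_Z^{-1}\pa_1,\qquad \cW(u,v):=(\pa_1u,v).
\end{equation}

\begin{lemma}{\bf (Linearization).}\label{lem:lin}
Let $d\cF$ be the differential of $\cF$ in $\zeta$. If $\Pi_0\chi=0$, then
\begin{gather}
d\cF_1[X\chi]=\Delta_Z\cL\chi+\e\{\chi,\cF_1\},\qquad d\cF_2[X\chi]=\e\{\chi,\cF_2\},\label{dF}\\
d\cF_2[h]=\{h_1,Z_2\}+\{Z_1,h_2\}=\dv(Ah).\label{dF2}
\end{gather}
Moreover, for $f\in\mathcal T$,
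\begin{equation}\label{sympl}
\cL(fu)=f\cL u+(\pa_tf)u,\qquad \pa_t\cW(u,v)=\cW(\cL u,v)+\cW(u,\cL v).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{dF2} is a direct computation. Also
\[
d\cF_1[h]=\sum_m\big(\{\pa_th_m,Z_m\}+\e\{\pa_t\zeta_m,h_m\}\big)+h_2 .
\]
For $h=X\chi$ we have $\pa_th_m=\{\pa_t\chi,Z_m\}+\e\{\chi,\pa_t\zeta_m\}$ and $h_2=\pa_1\chi+\e\{\chi,\zeta_2\}$. Both identities in \eqref{dF} now follow from the Jacobi identity.

The first formula in \eqref{sympl} holds because $\Delta_Z^{-1}\pa_1$ commutes with $f$. The second holds because
\[
\cW(\Delta_Z^{-1}\pa_1u,v)=-(\Delta_Z^{-1}\pa_1u,\pa_1v)=-\cW(u,\Delta_Z^{-1}\pa_1v).\qedhere
\]
\end{proof}

\section{Resonances and first approximation}\label{sec:4}

This section produces an approximate zero of $\cF$ and shows that its frequency depends on $\xi$ in a non-degenerate way.

\subsection{Resonances}

Fix a pattern of pairwise non-parallel vectors and let $k_i=M\tn_i$. Set
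\begin{equation}\label{gammaL}
\gamma_L(M):=\inf\big\{|\bar\omega\c\cdot\ell-\lambda(j)+\lambda(j')|:\ 0<|\ell|\le L,\ \ j,j'\in\Gamma\setminus S,\ \ j-j'=K\ell\big\}.
\end{equation}
Letting $j\to\infty$ we see that $|\bar\omega\cdot\ell|\geq\gamma_L$ for $0<|\ell|\le L$. Taking $j'=0$ we see that $|\bar\omega\cdot\ell-\lambda(K\ell)|\geq\gamma_L$ whenever $|\ell|\le L$ and $K\ell\in S^c$.

\begin{proposition}\label{prop:res}
Each $\gamma_L$ is continuous on $GL_2(\R)$. For almost every $M$ one has $\gamma_L(M)>0$ for all $L$.
\end{proposition}

\begin{proof}
The functions $M\mapsto\lambda(Mm)$, $m\in\Z^2$, are locally equi-Lipschitz. This gives continuity. For fixed $\ell$ the divisors tend to $\bar\omega\cdot\ell$ as $j\to\infty$. It therefore suffices to show that each divisor, and each $\bar\omega\cdot\ell$ with $\ell\neq0$, vanishes only for a null set of $M$.

Identify $\R^2$ with $\C$, so that $\lambda(j)={\rm Re}(1/j)$. Write $Mm=z\,m(\tau)$, where $m(\tau):=m_1+m_2\tau$, $z\in\C\setminus\{0\}$ and $\tau\in\C\setminus\R$. For $j=Mm$ and $j'=Mm'$ the divisor equals ${\rm Re}(\phi(\tau)/z)$, with
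\[
\phi(\tau)=\sum_i\frac{\ell_i}{\tn_i(\tau)}-\frac1{m(\tau)}+\frac1{m'(\tau)},\qquad m-m'=\sum_i\ell_i\tn_i .
\]
A term with $m=0$ or $m'=0$ is omitted. The divisor vanishes on a null set unless $\phi\equiv0$.

The functions $1/m(\tau)$ attached to pairwise non-parallel vectors are linearly independent, because their poles on the Riemann sphere correspond to distinct directions (at most one of the functions is constant). This settles the case of $\bar\omega\cdot\ell$. It also shows that, if $\phi\equiv0$, the terms belonging to each line through the origin cancel separately. So whenever $\ell_i\neq0$, one of $m,m'$ is a non-zero multiple of $\tn_i$. Hence $\ell$ has one or two non-zero components.

Suppose it has two, $\ell_i$ and $\ell_{i'}$. We may label them so that $m$ is parallel to $\tn_i$ and $m'$ to $\tn_{i'}$. Then $m=\ell_i\tn_i$, and the cancellation reads $\ell_i=1/\ell_i$. Thus $j\in S$, which is excluded.

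Suppose it has one, $\ell_i$. Then $m=t\tn_i$ and $m'=(t-\ell_i)\tn_i$ with $t$ rational. If $m$ or $m'$ is zero we find $\ell_i^2=1$, and the other vector is $\pm\tn_i$. Otherwise we find $t^2-\ell_it+1=0$, whose rational roots can only be $\pm1$. In each case $j$ or $j'$ lies in $S$, which is excluded.
\end{proof}

\subsection{The approximate solution}

\begin{proposition}\label{prop:lind}
Let $\tb\geq3$ and $\gamma_{\tb+2}>0$. There are polynomials in $\e$,
\[
\zeta^{[0]}=\sum_{n=0}^{\tb}\e^n\zeta^{(n)},\qquad \omega^{[0]}=\bar\omega+\sum_{n=1}^{\tb}\e^n\omega^{(n)},
\]
such that $\|\cF(\zeta^{[0]},\omega^{[0]})\|_2\le C|\e|^{\tb+1}$. Their coefficients are bounded and holomorphic in $\xi\in\cU_0$, and real for real $\xi$.

Each $\zeta^{(n)}$ is odd, satisfies $\Pi_0\zeta^{(n)}=0$, and contains only modes with $|\ell|\le n+1$ and $|\ell|\equiv n+1$ mod $2$. Finally $\omega^{(n)}=0$ for odd $n$, and $\omega^{(2)}=\mathbb A\xi$.
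\end{proposition}

\begin{proof}
The equation at order $\e^n$ is
\[
\bar\omega\cdot\pa_\theta\curl\zeta^{(n)}+\zeta_2^{(n)}+\omega^{(n)}\cdot\pa_\theta\Delta\chi^{(0)}=g_1,\qquad \dv\zeta^{(n)}=g_2 .
\]
Here $g_1$ is odd and $g_2$ is even, both are known from the lower orders, and $\Pi_0g=0$. By induction they contain only the modes listed for $\zeta^{(n)}$.

Put $\zeta^{(n)}=\nabla\Delta^{-1}g_2+\nabla^\perp\chi^{(n)}$. It remains to solve
\[
\Delta(\bar\omega\cdot\pa_\theta-\ii\lambda)\chi^{(n)}-\sum_i\omega_i^{(n)}|k_i|^2c_i\sin\theta_i=g_1-\pa_2\Delta^{-1}g_2 .
\]
The divisor $\bar\omega\cdot\ell-\lambda(K\ell)$ is non-zero if $K\ell\in S^c$. If $K\ell=\pm k_i$ it equals $\bar\omega\cdot(\ell\mp e_i)$, which vanishes only for $\ell=\pm e_i$. The right hand side is odd, so its component on these two modes is a multiple of $\sin\theta_i$. We absorb it in $\omega_i^{(n)}$, which is zero for odd $n$. All the other modes determine an even $\chi^{(n)}$.

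We compute $\omega^{(2)}$ in Eulerian variables. By Lemma \ref{lem:euler} we obtain $\Psi=\e\sum_i\sqrt{\xi_i}\sin\theta_i+O(\e^2)$ which, up to $O(\e^5)$, satisfies
\begin{equation}\label{fourier}
\ii|j|^2\big(\omega\cdot\ell-\lambda(j)\big)\Psi_\ell=\frac12\sum_{\ell'+\ell''=\ell}(j'\times j'')\big(|j''|^2-|j'|^2\big)\Psi_{\ell'}\Psi_{\ell''},
\end{equation}
where $j=K\ell$, $j'=K\ell'$ and $j''=K\ell''$.

Let $p=k_i$ and $q=\pm k_{i'}$ with $i'\neq i$. Set $D:=\lambda(p)+\lambda(q)-\lambda(p+q)$, which is non-zero. At order $\e^2$, equation \eqref{fourier} gives
\[
\Psi_{e_i\pm e_{i'}}=\frac{(p\times q)(|q|^2-|p|^2)}{\ii\,|p+q|^2D}\,\Psi_{e_i}\Psi_{\pm e_{i'}} .
\]
Insert this in \eqref{fourier} at $\ell=e_i$ and order $\e^3$. Parallel vectors do not interact, and $\Psi_{e_{i'}}\Psi_{-e_{i'}}=\e^2\xi_{i'}/4$ at leading order. We find
\[
\omega_i^{(2)}=\sum_{i'\neq i}\big(T(k_i,k_{i'})+T(k_i,-k_{i'})\big)\xi_{i'},\qquad T(p,q):=\frac{(p\times q)^2(|p|^2-|q|^2)(|p+q|^2-|q|^2)}{4|p|^2|p+q|^2D}.
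\]
Now $|p|^2|q|^2|p+q|^2D=E_+(p,q)$ and $E_+(p,-q)=E_-(p,q)$. With $s:=2p\cdot q$ this gives
\[
T(p,\pm q)=\frac{(p\times q)^2(|p|^2-|q|^2)|q|^2(|p|^2\pm s)}{4E_\pm}.
\]
Finally $(|p|^2+s)E_-+(|p|^2-s)E_+=2p_1|q|^2(|p|^2|q|^2-s^2)$. Therefore $T(p,q)+T(p,-q)=p_1|q|^4\mathsf S(p,q)$, as claimed.
\end{proof}

\begin{lemma}{\bf (Twist condition).}\label{lem:twist}
For every $\nu\geq2$ the rational function $\det\mathbb A$ of $(k_1,\dots,k_\nu)\in\R^{2\nu}$ is not identically zero. For $\nu=2,3$, every pattern of pairwise non-parallel vectors is generic.
\end{lemma}

\begin{proof}
Up to diagonal factors, $\mathbb A$ is the symmetric matrix $\mathbb S$ with entries $\mathsf S_{ii'}=\mathsf S(k_i,k_{i'})$ and zero diagonal. Its determinant is $-\mathsf S_{12}^2$ if $\nu=2$, and $2\,\mathsf S_{12}\mathsf S_{13}\mathsf S_{23}$ if $\nu=3$. As $M$ varies, each pair $(M\tn_i,M\tn_{i'})$ runs over all bases of $\R^2$. This proves both claims for $\nu=2,3$.

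We now pass from $\nu$ to $\nu+2$. Take $p=(1,11)$ and $q=(8,-34)$. Then $|p|^2=122$, $|q|^2=1220$ and $2p\cdot q=-732$, so that
\[
E_+(p,q)=1220\cdot488-8\cdot122\cdot610=0 .
\]
The numerator of $\mathsf S(p,q)$ is not zero.

Fix $k_3,\dots,k_{\nu+2}$ such that their matrix $\mathbb S'$ is defined and invertible, and such that $E_\pm(p,k_i)\neq0$ and $E_\pm(q,k_i)\neq0$. Let $(k_1,k_2)\to(p,q)$ inside the domain of $\mathsf S$. Then $|\mathsf S_{12}|\to\infty$, while the entries other than $\mathsf S_{12}=\mathsf S_{21}$ stay bounded. Hence
\[
\det\mathbb S=-\mathsf S_{12}^2\det\mathbb S'+O(|\mathsf S_{12}|)\neq0
\]
near the limit.
\end{proof}

\section{The linearized operator in the normal directions}\label{sec:5}

We now remove the modes in $S$ from $\cL$. The resulting operator is then diagonalized, up to a high power of $\e$, at the approximate solution.

\subsection{Splitting}

For admissible $(\zeta,\omega,\e)$ set
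\begin{equation}\label{chi}
\chi_i:=c_i^{-1}\Delta^{-1}\curl(A\,\pa_{\theta_i}\zeta),\qquad \chi_i^*:=\cos\theta_i ,
\end{equation}
and write $\bchi=(\chi_i)$, $\bchi^*=(\chi_i^*)$. The function $\chi_i$ is odd. Both $\chi_i-\sin\theta_i$ and its gradient are $O(\rho)$ in $\|\cdot\|_\sigma$.

Every $u$ with $\Pi_0u=0$ has a unique decomposition
\begin{equation}\label{split}
u=\mathsf Qu+\mathsf f(u)\cdot\bchi+\mathsf p(u)\cdot\bchi^*,\qquad \mathsf Qu\ \text{normal},\quad \mathsf f(u),\mathsf p(u)\in\mathcal T^\nu .
\end{equation}
Indeed, pairing with $\sin\theta_i$ and $\cos\theta_i$ gives a linear system for $(\mathsf f,\mathsf p)$ over the Banach algebra $\mathcal T$, whose matrix is $\frac12I+O(\rho)$. The three maps are $\mathcal T$-linear. The maps $\mathsf Q$ and $\mathsf p$ preserve parity, and $\mathsf f$ reverses it.

Define the linearized actions $\mathsf I(u)\in\mathcal T^\nu$ and the matrix $\mathsf B$ by
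\[
\mathsf I_i(u):=\cW(u,\chi_i),\qquad \mathsf B_{ii'}:=\mathsf I_i(\chi_{i'}^*)=-\tfrac12k_{i,1}\delta_{ii'}+O(\rho).
\]
The map $\mathsf I$ preserves parity. The matrix $\mathsf B$ is invertible over $\mathcal T$, because $\bar\omega_i\neq0$ means $k_{i,1}\neq0$. For normal $u$ put
\[
\mathsf Eu:=u-\bchi^*\cdot\mathsf B^{-1}\mathsf I(u),\qquad\text{so that}\qquad \mathsf I(\mathsf Eu)=0,\quad \mathsf Q\mathsf Eu=u .
\]
The \emph{operator in the normal directions} is $\cL^\perp:=\mathsf Q\cL\mathsf E$. All operators from now on in this section act on normal functions.

\begin{lemma}\label{lem:M}
One has $\cL^\perp=\pa_t+\cM$, where $\cM$ is momentum preserving and odd, and is real for real data. In the norm $|\cdot|_\sigma$, the operator $\cM$ is a bounded holomorphic function of $(\zeta,\omega,\e,\xi)$ on the set \eqref{adm}. It equals $-\ii\lambda$ at $(\zeta^{(0)},\bar\omega,0)$.
\end{lemma}

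\begin{proof}
By \eqref{sympl} and $\mathsf Q\chi_i^*=0$,
\begin{equation}\label{M}
\cM u=\mathsf Q\Delta_Z^{-1}\pa_1u-\big(\mathsf B^{-1}\mathsf I(u)\big)\cdot\mathsf Q\cL\bchi^* .
\end{equation}
Both $1-\mathsf Q$ and the last term are finite sums of operators of the form \eqref{rankone}. So the bound follows from \eqref{inverse}. Every ingredient is a polynomial or a uniformly convergent Neumann series, which gives holomorphy. The parity was recorded above.

At $(\zeta^{(0)},\bar\omega,0)$ we have $\chi_i=\sin\theta_i$. There $\mathsf I$ vanishes on normal functions, and $\cM=\Delta^{-1}\pa_1=-\ii\lambda$.
\end{proof}

\subsection{Linear normal form}

\begin{proposition}\label{prop:nf}
For every $\tb\geq3$ there is $L_*\geq\tb+2$, depending only on $\tb$, with the following property. If $\gamma_{L_*}>0$, there are polynomials in $\e$,
\[
\Phi^{[0]}=1+\sum_{n=1}^{\tb}\e^n\Phi^{(n)},\qquad \Lambda^{[0]}=\lambda+\sum_{n=2}^{\tb}\e^n\Lambda^{(n)},
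\]
such that at $(\zeta^{[0]},\omega^{[0]})$, for small $\e$,
\[
\big|(\Phi^{[0]})^{-1}\cL^\perp\Phi^{[0]}-\pa_t+\ii\Lambda^{[0]}\big|_2\le C|\e|^{\tb+1}.
\]
The $\Phi^{(n)}$ are even operators and the $\Lambda^{(n)}$ are odd sequences. They are bounded holomorphic functions of $\xi\in\cU_0$ in the norm $|\cdot|_2$. For real $\xi$ the $\Phi^{(n)}$ are real operators and the $\Lambda^{(n)}$ are real sequences.

Moreover
\begin{equation}\label{Cstar}
\sup_{j\in S^c}\ \sup_{\xi\in[1,2]^\nu}|\nabla_\xi\Lambda^{(2)}_j|\le C_* ,
\end{equation}
where $C_*$ is locally bounded in $M$ on the set $\{\gamma_{L_*}>0\}$.
\end{proposition}

\begin{proof}
At $(\zeta^{[0]},\omega^{[0]})$, Lemma \ref{lem:M} gives a convergent expansion $\cM=-\ii\lambda+\sum_{n\geq1}\e^n\cM^{(n)}$. By \eqref{inverse} and \eqref{M}, each $\cM^{(n)}$ is built from finitely many multipliers and multiplications by trigonometric polynomials. So its symbol is supported in $|\ell|\le d_n$, with $d_n$ depending only on $n$.

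By Proposition \ref{prop:lind}, changing $\e$ into $-\e$ amounts to translating $\e\zeta^{[0]}$ by $(\pi,\dots,\pi)$. It therefore conjugates $\cM$ by this translation. Hence $\cM^{(1)}(0,j)=0$.

We solve $(\pa_t+\cM)\Phi=\Phi(\pa_t-\ii\Lambda)$ order by order. By \eqref{comm} the equation at order $n$ is
\[
\ii\big(\bar\omega\cdot\ell-\lambda(j)+\lambda(j-K\ell)\big)\Phi^{(n)}(\ell,j)+\ii\Lambda_j^{(n)}\delta_{\ell0}=H^{(n)}(\ell,j).
\]
Here $H^{(n)}$ is a known odd symbol of order $-1$, supported in a set $|\ell|\le d_n'$ that depends only on $n$. Take $L_*$ larger than $\tb+2$ and than all $d'_n$ with $n\le\tb$. The mode $\ell=0$ determines $\Lambda^{(n)}$, and \eqref{gammaL} lets us divide on the other modes. Since $H^{(1)}=-\cM^{(1)}$, we get $\Lambda^{(1)}=0$. The estimate of the remainder is Taylor's formula.

The computation of $\Lambda^{(2)}$ uses only an upper bound on the $|k_i|$ and lower bounds on $\gamma_{L_*}$ and $\min_{\Gamma\setminus\{0\}}|j|$. This gives \eqref{Cstar}.
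\end{proof}

\section{Approximate inverse}\label{sec:6}

This section contains one step of the iteration. A \emph{state of width $\sigma$} is a quadruple $(\zeta,\omega,\Phi,\Lambda)$ such that:
\begin{itemize}
\item $(\zeta,\omega,\e)$ satisfies \eqref{adm} with $\rho/2$ in place of $\rho$;
\item $\Phi$ is an even operator on normal functions, with $|\Phi-1|_\sigma\le1/2$;
\item $(\Lambda_j)_{j\in S^c}$ is an odd sequence, with $|\Lambda-\lambda|_\sigma\le1$.
\end{itemize}
We set $\Lambda_0:=0$. The \emph{error} of the state is $\|\cF(\zeta,\omega)\|_\sigma+|\cR|_\sigma$, where
\[
\cR:=\Phi^{-1}\cL^\perp\Phi-\pa_t+\ii\Lambda .
\]
Its \emph{divisors} are the numbers
\begin{equation}\label{div}
d(\ell,j):=\omega\cdot\ell-\Lambda_j+\Lambda_{j-K\ell},\qquad \ell\neq0,\quad j,\ j-K\ell\in\Gamma\setminus S .
\end{equation}
They include $\omega\cdot\ell$ when $K\ell=0$, and $\omega\cdot\ell-\Lambda_{K\ell}$ when $K\ell\in S^c$.

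\begin{proposition}{\bf (Newton step).}\label{prop:step}
There are absolute integers $\mathtt r,\mu\geq4$, and a constant $C_0$, such that the following holds. Take a state of width $\sigma$ with error at most $\eta\le1/e$. Let $0<\delta\le\sigma-1$, let $N:=\mathtt r\,\delta^{-1}\log(1/\eta)$, and let $0<\kappa\le1/N$. Assume that $C_0\kappa^{-\mu}\eta\le1$ and
\begin{equation}\label{mel}
|d(\ell,j)|\geq\kappa^3/2\qquad\text{for all divisors with }|\ell|\le N .
\end{equation}
Then there are corrections $(\hat\zeta,\hat\omega,\hat\Phi,\hat\Lambda)$, with the same parities as the state and with $\Pi_0\hat\zeta=0$, such that
\[
\|\hat\zeta\|_{\sigma-\delta,1}+|\hat\omega|+|\hat\Phi|_{\sigma-\delta}+|\hat\Lambda|_{\sigma-\delta}\le C_0\kappa^{-\mu}\eta .
\]
The corrected quadruple has error at most $C_0\kappa^{-\mu}\eta^2$ at width $\sigma-\delta$. The corrections depend holomorphically on the state and on $\xi$, and are real for real data.
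\end{proposition}

The proof uses a fixed finite number of differentiations and truncations. We choose $\mathtt r$ larger than this number, and each such operation lowers the width by $\delta/\mathtt r$. By \eqref{cauchy} and \eqref{mel}:
\begin{itemize}
\item a differentiation costs a factor $\mathtt r/\delta\le\kappa^{-1}$;
\item a division by a divisor costs a factor $2\kappa^{-3}$;
\item applying $1-T_N$ gains a factor $\eta$.
\end{itemize}
We write $O_m$ for a quantity bounded by $C\kappa^{-\mu'}\eta^m$ at the current width, with $\mu'$ an absolute constant. For operators this refers to the norm $|\cdot|$. At the end $\mu$ is the largest of the exponents $\mu'$.

For $f\in\mathcal T$ let $\pa_N^{-1}f:=\pa_t^{-1}(T_Nf-\av f)$. If $f=O_m$, then
\begin{equation}\label{anti}
\pa_N^{-1}f=O_m,\qquad \pa_t\pa_N^{-1}f=f-\av f+O_{m+1}.
\end{equation}
Also, if $f\in\mathcal T$ is odd, $f=O_0$ and $\pa_tf=O_1$, then $f=O_1$. This follows by treating $T_Nf$ and $f-T_Nf$ separately.

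\begin{lemma}{\bf (Tangential directions).}\label{lem:tan}
One has
\[
\pa_{\theta_i}\zeta=c_iX\chi_i+O_1,\qquad \cL\chi_i=O_1,\qquad \mathsf I(\chi_i)=O_1 .
\]
\end{lemma}

\begin{proof}
Let $Y:=A\,\pa_{\theta_i}\zeta$. Since $\cF$ commutes with translations in $\theta$, we have $d\cF[\pa_{\theta_i}\zeta]=\pa_{\theta_i}\cF=O_1$. By \eqref{dF2}, $\dv Y=\pa_{\theta_i}\cF_2$.

Next, $Y+\e D\zeta\,Y=J\pa_{\theta_i}\zeta$. Apply $\Pi_0$, integrate by parts and use $\Pi_0\zeta=0$. This gives
\[
\Pi_0Y=\e\,\Pi_0\big(\cF_2\,\pa_{\theta_i}\zeta+\zeta\,\pa_{\theta_i}\cF_2\big)=O_1 .
\]
By \eqref{hodge}, $Y=c_i\nabla^\perp\chi_i+O_1$. Multiplying by $DZ$ and using $J=1+O_1$ we obtain the first claim.

It follows that $d\cF_1[X\chi_i]=O_1$, and \eqref{dF} gives the second claim.

Finally, $\cW(\chi_i,\chi_{i'})$ is odd, and its time derivative is $O_1$ by \eqref{sympl}. Hence it is $O_1$.
\end{proof}

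\begin{lemma}{\bf (Inversion of $\cL$).}\label{lem:inv}
Let $r=O_1$ be odd, with $\Pi_0r=0$. There are an even function $\chi=O_1$ with $\Pi_0\chi=0$, and a vector $\varpi=O_1$ in $\C^\nu$, such that
\[
\cL\chi+\varpi\cdot\bchi=r+O_2 .
\]
\end{lemma}

\begin{proof}
\emph{Actions.} Put $u_1:=\bchi^*\cdot\mathsf B^{-1}\pa_N^{-1}\mathsf I(r)$. This function is even, and $\mathsf I(u_1)=\pa_N^{-1}\mathsf I(r)$. Since $\mathsf I(r)$ is odd, \eqref{anti} gives $\pa_t\mathsf I(u_1)=\mathsf I(r)+O_2$.

\emph{Normal part.} Put
\[
g:=\mathsf Q(r-\cL u_1),\qquad v:=\Phi(\pa_t-\ii\Lambda)^{-1}T_N\Phi^{-1}g .
\]
Then $v=O_1$ is even. Since $\cL^\perp\Phi=\Phi(\pa_t-\ii\Lambda+\cR)$, we have $\cL^\perp v=g+O_2$.

Let $u:=u_1+\mathsf Ev$ and $r':=r-\cL u$. Then $r'=O_1$ is odd and $\mathsf Qr'=O_2$. Moreover $\mathsf I(u)=\mathsf I(u_1)$. By \eqref{sympl} and Lemma \ref{lem:tan},
\[
\mathsf I_i(r')=\mathsf I_i(r)-\pa_t\mathsf I_i(u)+\cW(u,\cL\chi_i)=O_2 .
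\]
Apply $\mathsf I$ to the decomposition \eqref{split} of $r'$. Since $\mathsf I(\chi_i)=O_1$ and $\mathsf f(r')=O_1$, we get $\mathsf B\,\mathsf p(r')=O_2$. Thus $r'=\mathsf f(r')\cdot\bchi+O_2$, where $\mathsf f(r')$ is even.

\emph{Phases.} Put
\[
\varpi:=\av\mathsf f(r'),\qquad \chi:=u+\big(\pa_N^{-1}\mathsf f(r')\big)\cdot\bchi .
\]
Then $\chi$ is even. By \eqref{sympl}, \eqref{anti} and Lemma \ref{lem:tan},
\[
\cL\chi=\cL u+(\mathsf f(r')-\varpi)\cdot\bchi+O_2=r-\varpi\cdot\bchi+O_2 .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:step}}]
\emph{Correction of the Jacobian.} Let
\[
h:=-(1-\Pi_0)\big(DZ\,\nabla\Delta^{-1}\cF_2\big)=O_1 .
\]
This is an odd vector field. By \eqref{dF2}, $d\cF_2$ annihilates functions of time only. Therefore
\[
d\cF_2[h]=-\dv(J\nabla\Delta^{-1}\cF_2)=-\cF_2+O_2 .
\]

\emph{Correction of the vorticity.} The function $\cF_1+d\cF_1[h]$ is odd and is annihilated by $\Pi_0$. Apply Lemma \ref{lem:inv} to $r:=-\Delta_Z^{-1}(\cF_1+d\cF_1[h])$, and set
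\[
\hat\zeta:=h+X\chi,\qquad \hat\omega_i:=\varpi_i/c_i .
\]
By Lemma \ref{lem:tan}, the variation of $\cF_1$ caused by $\hat\omega$ is
\[
\sum_{i,m}\hat\omega_i\{\pa_{\theta_i}\zeta_m,Z_m\}=\Delta_Z(\varpi\cdot\bchi)+O_2 .
\]
By \eqref{dF} and Lemma \ref{lem:inv}, the part of $\cF(\zeta+\hat\zeta,\omega+\hat\omega)$ of degree at most one in $(\hat\zeta,\hat\omega)$ is $O_2$. Since $\cF$ is a cubic polynomial in $(\zeta,\omega)$ and their derivatives, the rest is $O_2$ as well.

\emph{Correction of the diagonalization.} Mark the corrected objects with a $+$. If $C_0$ is large, $(\zeta_+,\omega_+,\e)$ satisfies \eqref{adm} with $3\rho/4$ in place of $\rho$. Lemma \ref{lem:M} and the Cauchy estimate then give $\cM_+-\cM=O_1$. Hence $\Phi^{-1}\cL_+^\perp\Phi=\omega_+\cdot\pa_\theta-\ii\Lambda+\cR'$, where
\[
\cR':=\cR+\Phi^{-1}(\cM_+-\cM)\Phi+\Phi^{-1}[\hat\omega\cdot\pa_\theta,\Phi]=O_1
\]
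is odd. Define
\[
\hat\Lambda_j:=\ii\cR'(0,j),\qquad \Upsilon(\ell,j):=\frac{\ii\cR'(\ell,j)}{d(\ell,j)}\quad(0<|\ell|\le N),
\]
with $\Upsilon(\ell,j):=0$ for all other $\ell$. Then $\hat\Lambda=O_1$ is odd and $\Upsilon=O_1$ is even.

Set $\Phi_+:=\Phi(1+\Upsilon)$ and $\Lambda_+:=\Lambda+\hat\Lambda$. By \eqref{comm} the new remainder is
\[
\cR_+=(1+\Upsilon)^{-1}\big((1-T_N)\cR'+\cR'\Upsilon+\ii\Upsilon\hat\Lambda+[\hat\omega\cdot\pa_\theta,\Upsilon]\big)=O_2 .
\]
All the formulas are holomorphic in the data. For real data $\cR'$ is real and odd, so its symbol is purely imaginary. Then $\hat\Lambda$ is a real sequence and $\Upsilon$ is a real operator.
\end{proof}

\section{The Nash--Moser nonlinear iteration}\label{sec:7}

Fix a generic pattern. Let $\tb:=16\mu$, and let $L_*$ be given by Proposition \ref{prop:nf}.

We first choose the matrices $M$. By Proposition \ref{prop:res}, almost every $M_0$ satisfies $\det\mathbb A\neq0$ and $\gamma_L(M_0)>0$ for all $L$. On a small neighborhood of such an $M_0$, the bound \eqref{Cstar} holds with a single $C_*$, and $|\mathbb A^T\ell|\geq c_*|\ell|$ with a single $c_*>0$. Put
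\begin{equation}\label{Lchoice}
L:=\max\{L_*,\,8C_*/c_*\},
\end{equation}
and shrink the neighborhood so that $\gamma_L>0$ on it. The union $\mathcal G'$ of these neighborhoods is open and has full measure. Let $\mathcal G$ be the cone generated by $\mathcal G'$.

Equation \eqref{beta} is invariant under $\psi\mapsto b^{-3}\psi(t/b,bx)$, $b>0$. This scaling multiplies the sites by $b$, the frequencies by $b^{-1}$, the amplitude $\e$ by $b^{-3}$, and $\mathbb A$ by $b^5$. So it preserves the conclusion of Theorem \ref{thm:2}, and we may assume $M\in\mathcal G'$.

For $n\geq0$ set
\[
\eta_n:=\e^{\tb(3/2)^n},\qquad \sigma_n:=1+2^{-n},\qquad N_n:=2\,\mathtt r\,\tb\,3^n\log(1/\e),\qquad \kappa_n:=\e^3N_n^{-\nu-1}.
\]
Note that $N_n=\mathtt r(\sigma_n-\sigma_{n+1})^{-1}\log(1/\eta_n)$. Since $\tb=16\mu$, for small $\e$ we have
\begin{equation}\label{small}
C_0\kappa_n^{-\mu}\le\eta_n^{-1/4}\qquad\text{for all }n\geq0 .
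\end{equation}
Let $h_0:=1/4$, $h_{n+1}:=\kappa_n^4$ and $\cO_0:=[1,2]^\nu$.

\begin{theorem}{\bf (Nash--Moser).}\label{thm:NM}
For small $\e$ there are compact sets $\cO_0\supseteq\cO_1\supseteq\cdots$ and states $(\zeta^{[n]},\omega^{[n]},\Phi^{[n]},\Lambda^{[n]})$ of width $\sigma_n$ with the following properties.
\begin{itemize}
\item[$(\mathcal P1)_n$] The $n$-th state is holomorphic in $\xi$ on the complex $h_n$-neighborhood $\cU_n$ of $\cO_n$, and is real for real $\xi$. Its error is at most $\eta_n$.
\item[$(\mathcal P2)_n$] If $d_n$ denotes the divisors of the $n$-th state, then
\[
\cO_{n+1}=\big\{\xi\in\cO_n:\ |d_n(\ell,j)|\geq\kappa_n^3\ \text{ for all divisors with }|\ell|\le N_n\big\}.
\]
On $\cU_{n+1}$ the states $n$ and $n+1$ differ by at most $\eta_n^{3/4}$, in the norms of Proposition \ref{prop:step}.
\item[$(\mathcal P3)_n$] $|\cO_n\setminus\cO_{n+1}|\le C\e N_n^{-1}$.
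\end{itemize}
\end{theorem}

\begin{proof}[Proof of $(\mathcal P1)_n$ and $(\mathcal P2)_n$]
Propositions \ref{prop:lind} and \ref{prop:nf} give the state $0$, with error $C\e^{\tb+1}\le\eta_0$. Suppose the states up to $n$ are constructed, and define $\cO_{n+1}$ as in $(\mathcal P2)_n$.

Let $m<n$. By the Cauchy estimate, on the $h_{m+1}/2$-neighborhood of $\cO_{m+1}$ the $m$-th correction has $\xi$-derivative at most
\begin{equation}\label{lip}
C\eta_m^{3/4}/h_{m+1}\le C\eta_m^{1/2}.
\end{equation}
Here we used \eqref{small} and $\mu\geq4$. So $\omega^{[n]}$ and all the $\Lambda_j^{[n]}$ have derivative at most $1$ on $\cU_{n+1}$. On each ball of radius $h_{n+1}$ centered in $\cO_{n+1}$, the divisors with $|\ell|\le N_n$ therefore vary by at most $(N_n+2)\kappa_n^4\le\kappa_n^3/2$. Hence \eqref{mel} holds on $\cU_{n+1}$.

Apply Proposition \ref{prop:step}. By \eqref{small} the corrections are at most $\eta_n^{3/4}$, and the new error is at most $\eta_n^{7/4}\le\eta_{n+1}$. The sum of all the corrections is $O(\e^3)$, and the state $0$ is $O(\e)$-close to $(\zeta^{(0)},\bar\omega,1,\lambda)$. So the new quadruple is again a state.
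\end{proof}

\subsection{Measure estimates}

We prove $(\mathcal P3)_n$. The quantity \eqref{lip} also bounds the Lipschitz constant of the $m$-th correction on $\cO_{m+1}$: for two points at distance more than $h_{m+1}/2$ one uses the sup norm instead of the derivative. Hence, on $\cO_n$,
\begin{equation}\label{freq}
\omega^{[n]}=\bar\omega+\e^2\mathbb A\xi+O(\e^3),\qquad \Lambda_j^{[n]}=\lambda(j)+\e^2\Lambda_j^{(2)}+O(\e^3).
\end{equation}
The remainders are measured in the Lipschitz norm, uniformly in $j$ and $n$. Moreover $|\Lambda_j^{[n]}|\le C_1\langle j\rangle^{-1}$.

\smallskip
\noindent\emph{Low frequencies.} If $|\ell|\le L$, then $|d_n(\ell,j)|\geq\gamma_L-C\e^2\geq\kappa_n^3$. No parameter is excluded.

\smallskip
\noindent\emph{Measure of a resonant set.} Let $|\ell|>L$, and let $\phi$ be either $\omega^{[n]}\cdot\ell$ or $d_n(\ell,j)$. Take $\xi,\xi'\in\cO_n$ with $\xi-\xi'$ parallel to $\mathbb A^T\ell$. By \eqref{freq}, \eqref{Cstar} and \eqref{Lchoice},
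\[
|\phi(\xi)-\phi(\xi')|\geq\e^2\big(c_*|\ell|-2C_*-C\e|\ell|\big)|\xi-\xi'|\geq\tfrac12c_*\e^2|\xi-\xi'| .
\]
By Fubini's theorem, for every $\alpha>0$,
\begin{equation}\label{single}
\big|\{\xi\in\cO_n:\ |\phi(\xi)|<\alpha\}\big|\le C\e^{-2}\alpha .
\end{equation}

\noindent\emph{Summability.} Fix $\ell$ with $L<|\ell|\le N_n$. First remove the set where $|\omega^{[n]}\cdot\ell|<\kappa_n$. Its measure is at most $C\e^{-2}\kappa_n$.

Suppose $|j|\geq6C_1/\kappa_n$. Then $|j-K\ell|\geq|j|/2$, because $|K\ell|\le CN_n$ and $\e$ is small. Therefore
\[
|\Lambda^{[n]}_j|+|\Lambda^{[n]}_{j-K\ell}|\le\kappa_n/2 ,
\]
and $|d_n(\ell,j)|\geq\kappa_n/2\geq\kappa_n^3$ outside the removed set.

There remain at most $C\kappa_n^{-2}$ values of $j\in\Gamma$. By \eqref{single}, each of them excludes a set of measure at most $C\e^{-2}\kappa_n^3$. Summing over $j$ and $\ell$,
\[
|\cO_n\setminus\cO_{n+1}|\le CN_n^\nu\e^{-2}\kappa_n=C\e N_n^{-1}.
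\]
This completes the proof of Theorem \ref{thm:NM}. \qed

\subsection{Conclusion of the proof of Theorem \ref{thm:2}}

Put $\mathcal C_\e:=\bigcap_n\cO_n$. By $(\mathcal P3)_n$, $|[1,2]^\nu\setminus\mathcal C_\e|\le C\e$. For $\xi\in\mathcal C_\e$ the states converge, at width $1$, to a real state $(\zeta,\omega,\Phi,\Lambda)$ with
\begin{equation}\label{limit}
\cF(\zeta,\omega)=0,\qquad \cL^\perp=\Phi(\pa_t-\ii\Lambda)\Phi^{-1},\qquad \Lambda_j\in\R .
\end{equation}
Lemma \ref{lem:euler} gives the solution $\Psi$ and its particle paths. The estimates \eqref{expansion} follow from $\|\zeta-\zeta^{(0)}\|_{1,1}\le C\e$, from \eqref{zeta0} and from \eqref{freq}.

For $|\ell|\le N_n$ the limit divisors differ from $d_n$ by at most $CN_n\eta_n^{3/4}\le\kappa_n^3/2$. Choose the least $n$ with $N_n\geq|\ell|$. We obtain, for some $c_\e>0$,
\begin{equation}\label{dioph}
|d(\ell,j)|\geq c_\e|\ell|^{-3\nu-3}\qquad\text{for all divisors}.
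\end{equation}
Letting $j\to\infty$ shows that $\omega$ is diophantine.

\smallskip
\noindent{\bf Linear stability.} A momentum preserving operator also acts on arbitrary functions $u=\sum_{j\in\Gamma}u_j(t)e^{\ii j\cdot a}$, by
\[
(Ru)_j(t)=\sum_\ell R(\ell,j)\,e^{\ii\omega\cdot\ell t}\,u_{j-K\ell}(t).
\]
If $|R|^0_1<\infty$, this action is bounded on every $H^s$, $s\in\R$, uniformly in $t$. Products and commutators with $\pa_t$ obey the same rules as before. So \eqref{sympl}, \eqref{split} and \eqref{limit} remain valid, with the pairing equal to the space average. Since $\cF=0$ and \eqref{dioph} holds, the proof of Lemma \ref{lem:tan} now gives $\cL\chi_i=0$ and $\mathsf I(\chi_i)=0$.

Let $\chi(t,a)$ have zero average and solve $\cL\chi=0$. Assume $\|\chi(t_0)\|_{H^s}\le1$ at some time $t_0$. By \eqref{sympl} the vector $p:=\mathsf I(\chi)$ is constant. Put $u:=\mathsf Q\chi$ and $f:=\mathsf f(\chi)$. Applying $\mathsf I$ to $\chi-\mathsf Eu$ we find
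\[
\chi=y+f\cdot\bchi,\qquad y:=\mathsf Eu+\bchi^*\cdot\mathsf B^{-1}p .
\]
The equation becomes $\cL y+(\pa_tf)\cdot\bchi=0$. Applying $\mathsf Q$ and $\mathsf f$ gives
\[
\cL^\perp u=-\mathsf Q\cL(\bchi^*\cdot\mathsf B^{-1}p),\qquad \pa_tf=-\mathsf f(\cL y).
\]

The right hand side of the first equation is an analytic normal function on $\T^\nu$. By \eqref{limit} and \eqref{dioph}, that equation has a particular solution of the same kind. Its homogeneous solutions are $\Phi e^{\ii\Lambda t}u_0$, with $\Lambda$ real. Hence $u$ and $\pa_tu$ are bounded in $H^s$. The second equation then shows that $\pa_tf$ is bounded. We have proved, for every $s\in\R$,
\begin{equation}\label{growth}
\|\chi(t)\|_{H^s}\le C_s(1+|t-t_0|)\,\|\chi(t_0)\|_{H^s},
\end{equation}
where $C_s$ may depend on the solution.

Finally, let $\dot w$ solve the linearization of \eqref{beta}:
\[
\pa_t\dot w+\{\psi,\dot w\}+\{\Delta^{-1}\dot w,\,w+x_2\}=0 .
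\]
The map $Z(t,\cdot)$ preserves area, and $(w+x_2)\circ Z=a_2$. Therefore $v:=\dot w\circ Z$ solves
\[
\pa_tv+\pa_1\Delta_Z^{-1}v=0 ,
\]
which is the adjoint of $\cL\chi=0$. So $(v,\chi)$ is constant in time. By duality, \eqref{growth} with $-s$ in place of $s$ gives $\|v(t)\|_{H^s}\le C_s(1+|t|)\|v(0)\|_{H^s}$. Composition with $Z(t,\cdot)$ and with its inverse is bounded on $H^s$, uniformly in $t$. Thus the same estimate holds for $\dot w$, and Theorem \ref{thm:2} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

\bibitem{BaM} P. Baldi, R. Montalto, \emph{Quasi-periodic incompressible Euler flows in 3D}, Adv. Math. 384 (2021).

\bibitem{BB} M. Berti, P. Bolle, \emph{A Nash--Moser approach to KAM theory}, Fields Inst. Commun. 75 (2015).

\bibitem{BHM} M. Berti, Z. Hassainia, N. Masmoudi, \emph{Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023).

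\bibitem{BFMT} R. Bianchini, L. Franzoi, R. Montalto, S. Terracina, \emph{Large amplitude quasi-periodic traveling waves in two dimensional forced rotating fluids}, Comm. Math. Phys. 406 (2025).

\bibitem{CF} N. Crouseilles, E. Faou, \emph{Quasi-periodic solutions of the 2D Euler equation}, Asymptot. Anal. 81 (2013).

\bibitem{EM} D. Ebin, J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970).

\bibitem{EW} T. Elgindi, K. Widmayer, \emph{Long time stability for solutions of a $\beta$-plane equation}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, \emph{Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher}, J. Differential Equations 354 (2023).

\bibitem{FFM} R. Feola, L. Franzoi, R. Montalto, \emph{Long time dynamics close to large amplitude quasi-periodic traveling waves in two dimensional forced rotating fluids}, arXiv:2604.09302.

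\bibitem{FG} R. Feola, F. Giuliani, \emph{Quasi-periodic traveling waves on an infinitely deep perfect fluid under gravity}, Mem. Amer. Math. Soc. 295 (2024), no. 1471; arXiv:2005.08280.

\bibitem{FMT} R. Feola, R. Montalto, S. Terracina, \emph{Time quasi-periodic three-dimensional traveling gravity water waves}, arXiv:2509.10318.

\bibitem{FMM} L. Franzoi, N. Masmoudi, R. Montalto, \emph{Space quasi-periodic steady Euler flows close to the inviscid Couette flow}, arXiv:2303.03302.

\bibitem{FV} U. Frisch, B. Villone, \emph{Cauchy's almost forgotten Lagrangian formulation of the Euler equation for 3D incompressible flow}, Eur. Phys. J. H 39 (2014).

\bibitem{GY} J. Geng, J. You, \emph{A KAM theorem for Hamiltonian partial differential equations in higher dimensional spaces}, Comm. Math. Phys. 262 (2006).

\bibitem{KP} S. Kuksin, J. P\"oschel, \emph{Invariant Cantor manifolds of quasi-periodic oscillations for a nonlinear Schr\"odinger equation}, Ann. of Math. 143 (1996).

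\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, \emph{KAM theory without action-angle variables}, Nonlinearity 18 (2005).

\bibitem{LHG} M. S. Longuet-Higgins, A. E. Gill, \emph{Resonant interactions between planetary waves}, Proc. Roy. Soc. London Ser. A 299 (1967).

\bibitem{LV} A. Luque, J. Villanueva, \emph{A KAM theorem without action-angle variables for elliptic lower dimensional tori}, Nonlinearity 24 (2011).

\bibitem{Mo} J. Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967).

\bibitem{Pe} J. Pedlosky, \emph{Geophysical Fluid Dynamics}, 2nd ed., Springer, 1987.

\bibitem{Po} J. P\"oschel, \emph{A lecture on the classical KAM theorem}, Proc. Sympos. Pure Math. 69 (2001).

\bibitem{PP} C. Procesi, M. Procesi, \emph{A KAM algorithm for the resonant non-linear Schr\"odinger equation}, Adv. Math. 272 (2015).

\bibitem{PW} F. Pusateri, K. Widmayer, \emph{On the global stability of a beta-plane equation}, Anal. PDE 11 (2018).

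\end{thebibliography}

\end{document}
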